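\documentclass{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\rank}{\operatorname{rank}}

\title{Large values of partial sums of Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the partial sums of the normalized Hecke eigenvalues of a cusp form are $\Omega_{\pm}(x^{1/4}(\log x)^c)$ for every $c<1/20$. The previous bound, proved by Hafner and Ivi\'c in 1989, exceeds $x^{1/4}$ by less than any power of $\log x$. We also gain a power of $\log x$ for $L$-functions of any integer degree $m\geq 2$, with no assumption on the signs of the coefficients.
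\end{abstract}

\section{Introduction}
Let $f$ be a cuspidal Hecke eigenform with normalized eigenvalues $\lambda_f(n)$, and put
$$S_f(x) := \sum_{n\leq x}\lambda_f(n).$$
It is conjectured that $S_f(x)\ll x^{1/4+\epsilon}$. In the other direction, for holomorphic $f$ on the full modular group, the general theorem of Chandrasekharan and Narasimhan \cite{CN} gives $S_f(x)=\Omega_{\pm}(x^{1/4})$. Hafner and Ivi\'c \cite{HI} sharpened this to
\begin{equation}
\label{HI}
S_f(x)=\Omega_{\pm}\Bigl(x^{1/4}\exp\Bigl(\frac{c_0(\log\log x)^{1/4}}{(\log\log\log x)^{3/4}}\Bigr)\Bigr)
\end{equation}
for some $c_0>0$. This is the analogue of a result of Corr\'adi and K\'atai \cite{CK} on the circle and divisor problems. To our knowledge, (\ref{HI}) has not been improved.

Much more is known for non-negative coefficients. For the error term $\Delta(x)$ in the divisor problem, Hardy \cite{H} gained a factor $(\log x)^{1/4}$ as early as 1916. After work of Hafner \cite{Ha} and Soundararajan \cite{S}, Lamzouri \cite{L} recently reached the conjecturally sharp bound
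$$\Delta(x)=\Omega_+\Bigl((x\log x)^{1/4}(\log\log x)^{\frac34(2^{4/3}-1)}\Bigr).$$
See \cite{KM} and \cite{RSV} for extensions of these methods. They bring many phases $\sqrt{nx}$ in Voronoi's formula close to integers, which requires no information about linear relations among square roots. When the coefficients change sign, one has to prescribe the phases separately, and such information is needed. Taking norms bounds a non-zero sum of $k$ square roots from below only by a quantity doubly exponentially small in $k$ (see \cite{BFMS}, and \cite{EHS}, \cite{AFIT} for more recent work on such sums). This is the reason for the $\log\log x$ in (\ref{HI}). We obtain a power of $\log x$ in spite of this difficulty.

\begin{thm}
\label{cusp}
Let $f$ be a holomorphic newform with trivial character, or a Hecke--Maass cusp form for $SL_2(\Z)$. For every $c<1/20$,
$$S_f(x)=\Omega_{\pm}\bigl(x^{1/4}(\log x)^c\bigr).$$
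In particular, Ramanujan's function satisfies $\sum_{n\leq x}\tau(n)=\Omega_{\pm}(x^{23/4}(\log x)^c)$.
\end{thm}

This is a special case of a theorem on Dirichlet series $L(s)=\sum a(n)n^{-s}$ with the following properties. The letter $p$ always stands for a prime.
\begin{itemize}
\item[(L1)] The series converges absolutely for $\re s>1$, and $(s-1)^kL(s)$ is entire of finite order for some integer $k\geq0$.
\item[(L2)] We have $\gamma(s)L(s)=W\,\overline{\gamma(1-\bar s)L(1-\bar s)}$, where $|W|=1$ and $\gamma(s)=Q^s\prod_j\Gamma(\lambda_js+\mu_j)$ is a finite product with $Q>0$, $\lambda_j>0$ and $\re\mu_j\geq-\lambda_j$. The degree $m:=2\sum_j\lambda_j$ is an integer and $m\geq2$.
\item[(L3)] The series $\sum_p|a(p)|p^{-\sigma}$ diverges for every $\sigma<1$.
\end{itemize}
Define
$$E(x):=\sum_{n\leq x}a(n)-\mathop{\rm Res}_{s=1}L(s)\frac{x^s}{s}.$$

\begin{thm}
\label{general}
Assume (L1), (L2) and (L3), and let $\varphi$ be Euler's function. For every
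$$c<\frac{m-1}{2m(2\varphi(m)+3)},$$
at least one of $\re E(x)$ and $\im E(x)$ is
$$\Omega_{\pm}\bigl(x^{\frac{m-1}{2m}}(\log x)^c\bigr).$$
\end{thm}

The theorem applies, for instance, to all symmetric power $L$-functions of a holomorphic eigenform for $SL_2(\Z)$. We do not expect its exponent to be sharp, since independent random phases would give $c=\frac{m-1}{2m}$ up to powers of $\log\log x$.

We do not improve the lower bound for an arbitrary sum of roots. Instead, we show that a far better bound holds on a positive proportion of any given set of primes, and this is enough.

\begin{thm}
\label{roots}
Let $m\geq2$ be an integer, $\epsilon>0$ and $M\geq M_0(m,\epsilon)$. Every set $\cP$ of primes in $(m,M]$ has a subset $\Lambda$ with $|\Lambda|\geq\frac{\epsilon}{4\varphi(m)+\epsilon}|\cP|$ such that
$$\Bigl|\sum_{p\in\Lambda}u_p\,p^{1/m}\Bigr|>\exp\bigl(-M^{2\varphi(m)+3+\epsilon}\bigr)$$
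for all integers $u_p$, not all zero, with $|u_p|\leq M$.
\end{thm}

If there were too many approximate relations, they would produce a finite Galois-stable set of points, half of which lie extremely close to another point of the set. An interpolation determinant, in the sense of Laurent \cite{La}, rules this out. Its non-vanishing comes from a convexity argument in OpenAI's work on Landau--Siegel zeros \cite{O}, which we take from the account of Banks \cite{B} and extend to arbitrary rank.

Implied constants may depend on $L$, $m$, $c$ and $\epsilon$.

\section{An explicit formula}
We read off the frequencies of $E$ from its Laplace transform. This device goes back to Hardy \cite{H}, and the computation below is close to that of Kaczorowski and Perelli \cite{KP}. Put
$$\kappa:=\frac{m+1}{2},\qquad h:=m\Bigl(Q^2\prod_j\lambda_j^{2\lambda_j}\Bigr)^{-1/m},$$
$$\nu_n:=hn^{1/m},\qquad w_n:=|a(n)|\,n^{-\kappa/m}.$$
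For large $T$ and real $\xi$, let
$$J(\xi):=\int_0^\infty E(t^m)e^{-t/T}e^{-i\xi t}\,dt.$$

\begin{lemma}
\label{explicit}
Assume (L1) and (L2). For $|\xi|\leq\log T$,
\begin{equation}
\label{Jupper}
J(\xi)\ll T^\kappa\sum_{n:\,|\nu_n-|\xi||\leq T^{-1/2}}w_n+T^{\kappa-1/4}.
\end{equation}
Moreover, there is a constant $c_1>0$ such that, for $\nu_n\leq\log T$,
\begin{equation}
\label{Jlower}
|J(\nu_n)|\geq c_1T^\kappa w_n-O(T^{\kappa-1/4}).
\end{equation}
\end{lemma}

Proof: Write $z=1/T+i\xi=|z|e^{i\psi}$ with $|\psi|<\pi/2$. Mellin inversion gives
$$\int_0^\infty\sum_{n\leq t^m}a(n)\,e^{-zt}dt=\frac1z\sum_{n=1}^\infty a(n)e^{-zn^{1/m}}=\frac{m}{2\pi i}\int_{(2)}L(s)\Gamma(ms)z^{-ms-1}ds.$$
Move the contour to $\re s=\sigma_0:=-1/(2m)$. This is allowed because $L$ has polynomial growth in the strip, by the Phragm\'en--Lindel\"of principle. Since $\int_0^\infty s^{-1}t^{ms}e^{-zt}dt=m\Gamma(ms)z^{-ms-1}$, the residue at $s=1$ is the Laplace transform of the term subtracted in the definition of $E$. The residue at $s=0$ is $L(0)/z\ll T$. The functional equation now gives
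\begin{equation}
\label{2.1}
J(\xi)=\frac{z^{-1/2}}{2\pi}\sum_{n=1}^\infty\frac{\overline{a(n)}}{n^{1-\sigma_0}}\int_{-\infty}^\infty G(\sigma_0+iv)\,n^{iv}z^{-imv}dv+O(T),
\end{equation}
where $G(s)=mW\Gamma(ms)\overline{\gamma(1-\bar s)}/\gamma(s)$. The function $G$ has no poles on the line of integration. By Stirling's formula, for $\pm v>0$,
$$G(\sigma_0+iv)=e^{-\pi m|v|/2}\Bigl(c_\pm|v|^{\kappa-1-i\theta}h^{imv}+O\bigl((1+|v|)^{\kappa-2}\bigr)\Bigr),$$
with $\theta=2\sum_j\im\mu_j$ and non-zero constants $c_\pm$.

Let $\eta_\pm=\pi/2\mp\psi$, $\eta=\min(\eta_+,\eta_-)$ and $l_n=\log(\nu_n/|z|)$. The integral in (\ref{2.1}) equals
\begin{equation}
\label{2.2}
\Gamma(\kappa-i\theta)\sum_{\pm}c_\pm\bigl(m(\eta_\pm\mp il_n)\bigr)^{-\kappa+i\theta}+O(\eta^{1-\kappa}).
\end{equation}
Note that $\sin\eta=1/(T|z|)$, that $\kappa\geq3/2$, and that $\sum|a(n)|n^{\sigma_0-1}$ converges. Hence the error terms in (\ref{2.1}) and (\ref{2.2}) contribute
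$$\ll T+T^{\kappa-1}|z|^{\kappa-3/2}\ll T^{\kappa-1/4}.$$

If $|\nu_n-|\xi||>T^{-1/2}$, then $|l_n|\gg\min(1,T^{-1/2}/|z|)$. All such $n$ together contribute
$$\ll|z|^{-1/2}\bigl(1+(T^{1/2}|z|)^\kappa\bigr)\ll T^{\kappa-1/4}.$$
For each remaining $n$ we have $|z|\asymp n^{1/m}$, and its contribution is
\begin{equation}
\label{2.3}
\ll|a(n)|\,n^{\sigma_0-1}|z|^{-1/2}(T|z|)^\kappa\asymp T^\kappa w_n.
\end{equation}
This proves (\ref{Jupper}).

If $\xi=\nu_n\leq\log T$, then $n$ is the only remaining index, because $|\nu_{n'}-\nu_n|\gg(\log T)^{1-m}$ for $n'\neq n$. In this case $\eta_+=\eta$, $l_n\ll\eta^2$ and $\eta_-\geq\pi/2$. So the term with $c_+$ has exactly the order in (\ref{2.3}), while the term with $c_-$ is $O(1)$. This proves (\ref{Jlower}).

\section{Interpolation at lattice points}
By the dimension of a finite subset of $\Z^d$ we mean that of its affine hull.

\begin{lemma}
\label{interp}
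Let $g\geq1$, and let $\Theta:\Z^d\to\C^k$ be a homomorphism. Suppose that, for every subgroup $H$ of $\Z^d$, the complex span of $\Theta(H)$ has dimension at least $(\rank H)/g$. Let $S\subset\Z^d$ have diameter at most $B$ in the maximum norm. Then every function $S\to\C$ has the form $x\mapsto P(\Theta x)$, where $P$ is a polynomial on $\C^k$ of total degree at most $d^2(dB+1)^g$.
\end{lemma}

Proof: The nearest point argument below is that of \cite{O} and \cite{B}, where $d=4$ and $k=3$. We add an induction on the dimension.

Let $D=\lfloor d(dB+1)^g\rfloor$. We show that degree $jD$ suffices for sets of dimension at most $j$. The case $j=0$ is trivial, so let $j\geq1$. It is enough to show that every non-empty set $S$ of dimension at most $j$ and diameter at most $B$ has a point $u$, and a polynomial $P$ of degree at most $jD$, with
\begin{equation}
\label{3.1}
P(\Theta u)\neq0,\qquad P(\Theta s)=0\quad\mbox{for }s\in S\setminus\{u\}.
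\end{equation}
Indeed, removing $u$ and repeating then gives a triangular system. By induction we may assume that $S$ has dimension exactly $j$, and after a translation that $0\in S$.

Let $\Omega$ be the convex hull of $S$, and let $H$ be the group of integer points in the real span of $S$. Let $Y$ be the complex span of $\Theta(H)$ and $l=\dim Y$, so that $j/g\leq l\leq j$. A point of $H$ is determined by $j$ suitable coordinates. Therefore
$$|H\cap j\Omega|\leq(jB+1)^j\leq(dB+1)^{gl}<\Bigl(\frac{D+l}{l}\Bigr)^l\leq\binom{D+l}{l}.$$
So there is a non-zero polynomial $F$ on $Y$, of degree at most $D$, which vanishes on $\Theta(H\cap j\Omega)$. Extend $F$ to $\C^k$ by a linear projection onto $Y$. It does not vanish on all of $\Theta(H)$, since this group contains the integer span of a basis of $Y$.

Among the points $v\in H$ with $F(\Theta v)\neq0$, choose one at least Euclidean distance from $j\Omega$. Let $y$ be the point of $j\Omega$ nearest to $v$, and put $w=v-y\neq0$. The linear form $x\mapsto w\cdot x$ attains its maximum over $\Omega$ at $y/j$. Let $S'$ be the set of points of $S$ at which this maximum is attained. As $w$ lies in the span of $S$, the set $S'$ has dimension at most $j-1$. By Carath\'eodory's theorem, $y/j$ is a convex combination of at most $j$ points of $S'$. Let $u$ be one of them with weight at least $1/j$. Then
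$$y-u+s\in j\Omega\quad\mbox{for every }s\in S.$$

Now let $s\in S\setminus S'$, so that $w\cdot(u-s)>0$. For $0<t<1$, the point $y-u+s+t(u-s)$ lies in $j\Omega$ by convexity. Its distance from $v-u+s$ is $|w-t(u-s)|$, which is less than $|w|$ for small $t$. By the choice of $v$,
$$F(\Theta(v-u+s))=0.$$
By induction there is a polynomial $P_1$ of degree at most $(j-1)D$ with $P_1(\Theta u)=1$ and $P_1(\Theta s)=0$ for $s\in S'\setminus\{u\}$. Then $P(z)=F(z+\Theta(v-u))P_1(z)$ satisfies (\ref{3.1}), and the lemma follows.

\section{Proof of Theorem \ref{roots}}
Write $\varphi=\varphi(m)$, and put
$$q=1+\frac{\epsilon}{4\varphi},\qquad\eta=\exp\bigl(-M^{2\varphi+3+\epsilon}\bigr).$$
Call a non-zero vector $u\in\Z^{\cP}$ a {\em relation} if $|u_p|\leq M$ for all $p$ and $|\sum u_pp^{1/m}|\leq\eta$. Let $\Lambda$ be a maximal subset of $\cP$ on which no relation is supported. We must show that $|\Lambda|\geq(1-1/q)|\cP|$. Suppose that this is false.

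\begin{lemma}
\label{matrix}
There are distinct primes $p_1,\dots,p_n\in\cP$, with $n\geq1$, and vectors $c_1,\dots,c_n$ in some $\Z^k$ such that, with $\alpha_i=p_i^{1/m}$,
\begin{equation}
\label{4.1}
\|c_i\|_\infty\leq M^{2M+2},\qquad\Bigl\|\sum_{i=1}^n\alpha_ic_i\Bigr\|_\infty\leq M^{2M+1}\eta,
\end{equation}
and
\begin{equation}
\label{4.2}
\rank\{c_i:i\in I\}\geq|I|/q\quad\mbox{for every }I\subset\{1,\dots,n\}.
\end{equation}
\end{lemma}

Proof: For each $p\in\cP\setminus\Lambda$, maximality gives a relation supported on $\Lambda\cup\{p\}$ with $u_p\neq0$. These relations are linearly independent, and there are more than $|\cP|/q$ of them. Let $U$ be their rational span. For $X\subset\cP$, let $U_X$ be the space of vectors in $U$ supported on $X$. Choose a minimal non-empty set $X=\{p_1,\dots,p_n\}$ with $\dim U_X\geq|X|/q$, and put $k=\dim U_X$.

A combination of our relations lies in $U_X$ exactly when its coefficients solve a certain homogeneous linear system. This system has at most $M$ unknowns and integer coefficients of size at most $M$. By Cramer's rule, its solution space has a basis of integer vectors with entries of size at most $M^{2M}$. Take the resulting basis of $U_X$ as the rows of a $k\times n$ matrix, and let $c_1,\dots,c_n$ be its columns. Then (\ref{4.1}) holds.

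For non-empty $I$, put $X'=\{p_i:i\notin I\}$. By the minimality of $X$,
$$\rank\{c_i:i\in I\}=k-\dim U_{X'}\geq\frac nq-\frac{n-|I|}{q}=\frac{|I|}{q},$$
which is (\ref{4.2}).

\bigskip

Let $\omega=e^{2\pi i/m}$, and define the linear map
$$\Theta:\C^n\to\C^k,\qquad\Theta x=\sum_{i=1}^nx_i\alpha_ic_i.$$
For a $\Q(\omega)$-subspace $V$ of $\Q(\omega)^n$, let $\rho(V)$ be the dimension of the complex span of $\Theta(V)$. The next lemma extends (\ref{4.2}) to all such subspaces. It rests on the uniqueness argument for Harder--Narasimhan filtrations, as used in Diophantine approximation by Faltings and W\"ustholz \cite{FW}.

\begin{lemma}
\label{stable}
We have $\rho(V)\geq(\dim V)/q$ for every $V$.
\end{lemma}

Proof: Put $e(V)=\dim V-q\rho(V)$. Since $\rho(V+V')+\rho(V\cap V')\leq\rho(V)+\rho(V')$, we have
$$e(V+V')+e(V\cap V')\geq e(V)+e(V').$$
So the sum of two subspaces which maximize $e$ also maximizes $e$. Hence there is a unique largest maximizer $V_0$.

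As $p_i>m$, the prime $p_i$ is unramified in $K_i=\Q(\omega,\alpha_j:j\neq i)$. By Eisenstein's criterion, $\alpha_i$ has degree $m$ over $K_i$. Thus there is an automorphism $\sigma_i$ of $K_i(\alpha_i)$ over $K_i$ with $\sigma_i(\alpha_i)=\omega\alpha_i$. Let $g_i$ be the map which multiplies the $i$-th coordinate by $\omega$. Then $\sigma_i(\Theta x)=\Theta(g_ix)$ for $x\in\Q(\omega)^n$. A field automorphism preserves the rank of a matrix, so $e(g_iV)=e(V)$ for all $V$, and therefore $g_iV_0=V_0$.

Since $(g_i-1)/(\omega-1)$ is the projection onto the $i$-th axis, $V_0$ is spanned by coordinate vectors. Now (\ref{4.2}) gives $e(V_0)\leq0$, which proves the lemma.

\bigskip

We can now build the determinant. Let $\cD_y$ be the set of elements of $\Z[\omega]$ all of whose conjugates have modulus at most $y$. Counting lattice points in the Minkowski embedding gives $|\cD_y|=v_my^\varphi+O(y^{\varphi-1})$ with $v_m>0$. So we can choose $y\ll n$ with $|\cD_{y-1}|\geq(1-\frac1{2n})|\cD_y|$. Put
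$$S=\cD_y^{\,n},\qquad S_0=\cD_{y-1}^{\,n},\qquad N=|S|,\qquad\mathbf 1=(1,\dots,1).$$
Then
\begin{equation}
\label{4.3}
|S_0|\geq N/2,\qquad S_0+\mathbf 1\subset S,\qquad\log N\ll M\log M.
\end{equation}

Identify $\Z[\omega]^n$ with $\Z^{\varphi n}$ by means of a fixed basis of $\Z[\omega]$. Then $S$ has diameter $O(n)$. A subgroup of rank $j$ spans a $\Q(\omega)$-subspace of dimension at least $j/\varphi$. By Lemma \ref{stable}, we may therefore apply Lemma \ref{interp} with $d=\varphi n$ and $g=\varphi q$. It gives monomials $P_1,\dots,P_N$ of degree at most $r$, where
$$1\leq r\ll M^{2+2\varphi q},$$
such that
$$\delta_S:=\det\bigl(P_j(\Theta x)\bigr)_{x\in S,\ 1\leq j\leq N}\neq0.$$

The number $\delta_S$ is an algebraic integer. Any automorphism $\sigma$ of $\overline{\Q}$ sends each $\alpha_i$ to some $\omega^{e_i}\alpha_i$. Hence $\sigma(\Theta x)=\Theta x'$, where $x_i'=\omega^{e_i}\sigma(x_i)$. The map $x\mapsto x'$ permutes $S$, so $\sigma(\delta_S)=\pm\delta_S$. It follows that $\delta_S^2$ is a non-zero rational integer, and
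\begin{equation}
\label{4.4}
|\delta_S|\geq1.
\end{equation}

Let $A=M^{3M}$. For large $M$, (\ref{4.1}) gives $\|\Theta x\|_\infty\leq A$ on $S$, and $\|\Theta\mathbf 1\|_\infty\leq A\eta$. So all entries of the matrix have size at most $A^r$, and
$$|P_j(\Theta x)-P_j(\Theta(x+\mathbf 1))|\leq rA^r\eta\quad\mbox{for }x\in S_0.$$
For all $x\in S_0$ simultaneously, subtract the row of $x+\mathbf 1$ from the row of $x$. When the rows are ordered by $\re x_1$, this operation is unitriangular, so it does not change the determinant. By (\ref{4.3}) and (\ref{4.4}),
$$1\leq N!\,(rA^r)^N\eta^{N/2}.$$
Therefore
$$M^{2\varphi+3+\epsilon}=\log\frac1\eta\leq2\log(NrA^r)\ll M^{3+2\varphi q}\log M=M^{2\varphi+3+\epsilon/2}\log M.$$
This is false for large $M$, and Theorem \ref{roots} is proved.

\section{Starting the proof of Theorem \ref{general}}
We may assume that $c>0$. Put
$$b=\frac{m-1}{2m}=1-\frac{\kappa}{m},\qquad C=2\varphi(m)+3+\epsilon,$$
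where $\epsilon>0$ is so small that
\begin{equation}
\label{5.0}
Cc<b-6\epsilon.
\end{equation}
By (L1),
\begin{equation}
\label{5.1}
\sum_{n\leq y}w_n\ll y^{b+\epsilon}.
\end{equation}

By (L3), there are arbitrarily large $M$ with $\sum_{M/2<p\leq M}|a(p)|\geq M^{1-\epsilon}$. We consider only such $M$. The primes with $|a(p)|\leq1/M$ contribute at most $1$ to this sum, and $a(p)\ll M^2$ by (L1). Splitting dyadically according to the size of $|a(p)|$, we find a number $V$ and a set $\cP$ of primes in $(M/2,M]$ such that
$$|a(p)|\geq V\ \mbox{ for }p\in\cP,\qquad V|\cP|\gg M^{1-2\epsilon}.$$
Let $\Lambda$ be the subset of $\cP$ given by Theorem \ref{roots}. Then
\begin{equation}
\label{5.2}
\sum_{p\in\Lambda}w_p\gg M^{b-2\epsilon}.
\end{equation}

Take $T=\exp(4M^C)$. For $u\in\{0,\pm1\}^\Lambda$, write
$$\xi_u=\sum_{p\in\Lambda}u_p\nu_p,\qquad|u|=\sum_{p\in\Lambda}|u_p|.$$
We have $|\xi_u|\leq hM^{3/2}\leq\log T$, so Lemma \ref{explicit} applies to every $\xi_u$. By Theorem \ref{roots},
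\begin{equation}
\label{5.3}
|\xi_u-\xi_{u'}|>hT^{-1/4}>2T^{-1/2}\quad\mbox{for }u\neq u'.
\end{equation}

For $F(t)$ equal to $\re E(t^m)$ or $\im E(t^m)$, let
$$J_F(\xi)=\int_0^\infty F(t)e^{-t/T}e^{-i\xi t}dt.$$
Since $|J_F(\xi)|\leq\frac12(|J(\xi)|+|J(-\xi)|)$, the bound (\ref{Jupper}) also holds for $J_F$. By (\ref{Jlower}) and (\ref{5.2}), at least one of the two choices of $F$ satisfies
\begin{equation}
\label{5.4}
\sum_{p\in\Lambda}|J_F(\nu_p)|\gg T^\kappa M^{b-2\epsilon}.
\end{equation}
Fix a choice for which this holds with arbitrarily large $M$.

We test $F$ against a Riesz product, as Gangadharan \cite{G} and Corr\'adi and K\'atai \cite{CK} did. We know nothing about relations between $\Lambda$ and the other frequencies $\nu_n$. Their effect is controlled by giving the product a small amplitude, a device familiar from Drury's work on Sidon sets \cite{D}.

\begin{lemma}
\label{riesz}
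Let $\delta=M^{-4\epsilon}$, write $J_F(\nu_p)=|J_F(\nu_p)|e^{i\vartheta_p}$, and put
$$R(t)=\prod_{p\in\Lambda}\bigl(1+\delta\cos(\nu_pt+\vartheta_p)\bigr).$$
Then $0\leq R(t)\leq2^M$ and, for large $M$,
\begin{equation}
\label{5.5}
\int_0^\infty F(t)R(t)e^{-t/T}dt\gg T^\kappa M^{b-6\epsilon},
\end{equation}
\begin{equation}
\label{5.6}
\int_0^\infty t^{\kappa-1}R(t)e^{-t/T}dt\ll T^\kappa.
\end{equation}
\end{lemma}

Proof: The bounds on $R$ are clear. Expand $R(t)=\sum_ur_ue^{-i\xi_ut}$. Then $|r_u|=(\delta/2)^{|u|}$ and $\sum_u|r_u|\leq2^M=T^{o(1)}$. The integral in (\ref{5.5}) is $\sum_ur_uJ_F(\xi_u)$. By (\ref{5.4}), the terms with $|u|=1$ contribute
\begin{equation}
\label{5.7}
\delta\sum_{p\in\Lambda}|J_F(\nu_p)|\gg T^\kappa M^{b-6\epsilon}.
\end{equation}

We apply (\ref{Jupper}) to the other terms. Its error term contributes $O(2^MT^{\kappa-1/4})=o(T^\kappa)$ in all. For $u=0$ the sum over $n$ is empty. By (\ref{5.3}), a given $n$ satisfies $|\nu_n-|\xi_u||\leq T^{-1/2}$ for at most two vectors $u$. For such $u$ we have $\nu_n\leq2|u|hM^{1/m}$, that is, $n\leq(2|u|)^mM$. By (\ref{5.1}), what remains is
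$$\ll T^\kappa\sum_{j\geq2}\Bigl(\frac\delta2\Bigr)^j\sum_{n\leq(2j)^mM}w_n\ll T^\kappa\delta^2M^{b+\epsilon}=T^\kappa M^{b-7\epsilon}.$$
This is of smaller order than (\ref{5.7}), so (\ref{5.5}) holds.

Finally, by (\ref{5.3}) with $u'=0$, the integral in (\ref{5.6}) is
$$\Gamma(\kappa)\sum_ur_u\Bigl(\frac1T+i\xi_u\Bigr)^{-\kappa}\ll T^\kappa+2^MT^{\kappa/2}\ll T^\kappa.$$

\section{Completion of the proof}
Suppose that $F(t)\leq t^{\kappa-1}(\log t)^c$ for all $t\geq t_0$, where $t_0\geq2$. The function $F$ is bounded on $(0,t_0]$. So the ranges $t\leq t_0$ and $t\geq T^2$ contribute at most $O(2^M)$ to the integral in (\ref{5.5}). Since $R\geq0$, (\ref{5.6}) gives
\begin{equation*}
\begin{split}
\int_0^\infty F(t)R(t)e^{-t/T}dt&\leq(2\log T)^c\int_0^\infty t^{\kappa-1}R(t)e^{-t/T}dt+O(2^M)\\
&\ll T^\kappa M^{Cc}.
\end{split}
\end{equation*}
By (\ref{5.0}), this contradicts (\ref{5.5}) for large $M$. Hence $F(t)>t^{\kappa-1}(\log t)^c$ for arbitrarily large $t$.

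The same argument applies to $-F$, which also satisfies (\ref{Jupper}) and (\ref{5.4}). With $x=t^m$ we have $t^{\kappa-1}=x^b$, and Theorem \ref{general} follows.

\section{Cusp forms}
It remains to check (L1), (L2) and (L3). We use the standard properties of automorphic and Rankin--Selberg $L$-functions, for which see \cite[Chapter 5]{IK}.

Let $\pi$ be a unitary cuspidal automorphic representation of $GL(m)$ over $\Q$, with $m\geq2$. Then $L(s,\pi)=\sum a(n)n^{-s}$ is entire and satisfies (L1) and (L2). Suppose that $\pi$ satisfies the Ramanujan conjecture at the unramified primes. The simple pole of $L(s,\pi\times\tilde\pi)$ at $s=1$ then gives
\begin{equation}
\label{7.1}
\sum_p\frac{|a(p)|^2}{p^\sigma}=\log\frac1{\sigma-1}+O(1)\quad\mbox{as }\sigma\to1^+.
\end{equation}
As $a(p)$ is bounded, $\sum|a(p)|/p$ diverges and (L3) holds. By Deligne's bound, this covers holomorphic newforms. By the theorem of Newton and Thorne \cite{NT}, it also covers the symmetric powers of holomorphic eigenforms for $SL_2(\Z)$.

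For a Hecke--Maass cusp form on $SL_2(\Z)$, formula (\ref{7.1}) still holds. Indeed, the Satake parameters have size at most $p^{7/64}$ by \cite{KS}, so the higher prime powers contribute $O(1)$. The numbers $a(p)^2-1$ are the coefficients at primes of the symmetric square, which is cuspidal on $GL(3)$ by \cite{GJ}. The logarithm of its Rankin--Selberg $L$-function has non-negative coefficients, and so
$$\sum_p\frac{a(p)^4}{p^\sigma}\ll\log\frac1{\sigma-1}.$$
H\"older's inequality and (\ref{7.1}) give $\sum|a(p)|p^{-\sigma}\gg\log\frac1{\sigma-1}$, and (L3) holds again.

For the forms in Theorem \ref{cusp}, $E(x)=S_f(x)$ is real, $m=2$ and $\varphi(m)=1$. Thus Theorem \ref{general} applies with any $c<1/20$.

Lastly, let $\lambda_f(n)=\tau(n)n^{-11/2}$. Moving the contour in Perron's formula to $\re s=1/8$ and using the convexity bound, we get $\int_0^xS_f(y)\,dy\ll x^{9/8}$. Partial summation then gives
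$$\sum_{n\leq x}\tau(n)=x^{11/2}S_f(x)-\frac{11}{2}\int_0^xS_f(y)y^{9/2}dy=x^{11/2}S_f(x)+O(x^{45/8}).$$
Since $45/8<23/4$, this completes the proof of Theorem \ref{cusp}.

\end{document}
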